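\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{The Order of Magnitude of the Shortest Identity\\ in Finite Simple Groups of Lie Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the length of the shortest identity in a finite simple group of Lie type up to an absolute constant factor, uniformly in the rank and the field, apart from four families of rank at most two. The main tool is a new bound on the diameters of finite simple groups.
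\end{abstract}

\section{Introduction}

An \emph{identity} of a group $G$ is a non-trivial word in a free group that takes the value $1$ under every substitution from $G$. Write $\alpha(G)$ for the least length of an identity.

Let $G$ be a finite simple group of Lie type over $\F_q$, where $q=p^f$. By its rank $r$ we mean the rank of the ambient algebraic group. Following Bradford and Thom \cite{BT}, we attach to $G$ the following integer $a$. For even $q$ we regard $B_l(q)$ as $C_l(q)$.

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}\hline
type & $A_l,\ {}^2A_l$ & $B_l\ (l\ge3),\ {}^2D_l$ & $C_l$ & $D_l$ ($l$ even, $q$ odd) & other $D_l$\\ \hline
$a$ & $\lfloor (l+1)/2\rfloor$ & $2\lfloor l/2\rfloor$ & $l$ & $l-2$ & $l-1$\\ \hline
\end{tabular}

\medskip
\begin{tabular}{|c|c|c|c|c|c|}\hline
type & $G_2,\ {}^2G_2$ & ${}^2F_4$ & ${}^3D_4$ & $F_4,\ E_6,\ {}^2E_6$ & $E_7,\ E_8$\\ \hline
$a$ & $1$ & $2$ & $3$ & $4$ & $7$\\ \hline
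\end{tabular}
\end{center}

\begin{thm}\label{main}
There is an absolute constant $C$ such that every finite simple group $G$ of Lie type over $\F_q$, not of type $A_2$, ${}^2A_2$, $G_2$ or ${}^2B_2$, satisfies
\[ \frac{q^a-1}{3}\le\alpha(G)\le Cq^a. \]
The upper bound is achieved by a word in two variables.
\end{thm}

The lower bound is known \cite{Ha,BT}. The upper bound removes from the theorem of \cite{BT} both the logarithmic factors and the dependence on the rank. To obtain it we need random words to mix in time $q^{o(r)}$ for every generating pair, so we first prove the following. Here $\diam(G)$ is the largest diameter of a connected Cayley graph of $G$.

\begin{thm}\label{diam}
\begin{enumerate}
\item[(i)] Every non-abelian finite simple group satisfies $\diam(G)\le\exp(C\sqrt{\log|G|})$, with $C$ absolute.
\item[(ii)] If $G$ is of Lie type of rank $r$ over $\F_q$, then $\diam(G)\le q^{o(r)}$ as $|G|\to\infty$.
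\end{enumerate}
\end{thm}

The idea is that a very small spectral gap produces an almost invariant subspace of small dimension. If the generating set has the smallest possible gap, then distinct short elements act on this subspace by operators that are far apart. Counting them gives (i), without the classification of finite simple groups. For bounded $q$, a descent through centralizers and stabilizers gives (ii).

\begin{rem}
We do not settle the four excluded families. There the bounds of \cite{BT} still stand: $\alpha(G)$ lies between constant multiples of $q$ and $q(\log q)^{O(1)}$ for $A_2$, ${}^2A_2$ and $G_2$, and between constant multiples of $\sqrt q$ and $q$ for ${}^2B_2$. Our identities come from a random construction and are not explicit.
\end{rem}

An extension with abelian kernel or quotient changes $\alpha$ by at most a constant factor (see \S\ref{upper}). In particular we have:

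\begin{cor}
For all $q$ and all $n\ge2$ with $n\ne3$, the ratio $\alpha(GL_n(q))/q^{\lfloor n/2\rfloor}$ lies between two positive absolute constants.
\end{cor}

\subsection{Notation and Definitions}

The letters $C,c$ denote positive absolute constants, which may change from line to line. We put $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. Given a generating set, $|g|$ is the word length and $B_t$ is the ball of radius $t$. The class of simple groups of Lie type in characteristic $p$ is $\Lie(p)$. If $H$ is finite with soluble radical $M$, its \emph{socle factors} are the simple direct factors of the socle of $H/M$. We use the following standard facts about finite groups.

\begin{enumerate}
\item[(F1)] The normal closure of $Y\subseteq H$ is generated by the $y^g$ with $y\in Y$ and $|g|\le\log_2|H|$ (Milnor's argument: a chain of subgroups has length at most $\log_2|H|$). So $H'$ is generated by elements of length at most $4+2\log_2|H|$. If $H$ is abelian of exponent $e$, then $\diam(H)\le e\log_2|H|$.

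\item[(F2)] Let $S$ be a symmetric generating set, and let $\lambda(S)$ be the least non-zero eigenvalue of $1-\E_{s\in S}\,s$ on $\ell^2(H)$. The diameter with respect to $S$ is at most $C\lambda(S)^{-1}\log|H|$. After at least $C|S|\diam(H)^2\log|H|$ steps, the lazy random walk lies in a given set with probability at least half its density (see \cite[\S3]{KT}).

\item[(F3)] For a prime $\ell\ne p$, the $\ell$-subgroups of $GL_n(q)$ are monomial over $\overline\F_q$, so their elementary abelian sections have rank at most $2n$. Suppose a direct product of $m$ non-abelian simple groups is a section of $GL_n(q)$. Taking $\ell\in\{2,3,5\}$ shows that $m\le4n$, and that the degrees of the alternating factors sum to $O(n)$.

\item[(F4)] A non-abelian simple section of $GL_n(q)$ is in $\Lie(p)$, or is alternating, or has order at most $\exp(C\log^2n)$ (Feit--Tits and Landazuri--Seitz; see \cite[\S5.3]{KL}).

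\item[(F5)] A soluble subgroup of $GL_n(q)$ has derived length $O(\log 2n)$ \cite{Ne}, and its Hall $p'$-subgroups have order at most $q^{9n/4}$ \cite{Pa,Wo}.

\item[(F6)] If $T$ is non-abelian simple, then $\Out(T)$ has derived length at most $3$ and order $O(\log|T|)$.
\end{enumerate}

\section{Previous Work}

Jones \cite{Jo} showed that no identity holds in infinitely many simple groups of Lie type. Hadad \cite{Ha} made this quantitative, proving $\alpha(PSL_2(q))\ge(q-1)/3$ and stating the bound $\alpha(G)<(31r+2)^3q^{31r}$. Kozma and Thom \cite{KT} found a gap in the proof of the latter. They proved $\alpha(G)=O(q^{155r})$ and $\alpha(PSL_n(q))\le e^{O(\sqrt n\log n)}q^{n-1}$.

The closest earlier work is that of Bradford and Thom \cite{BT}. For each fixed type $X$ they obtained $\alpha(X(q))=O_X(q^a(\log q)^{O_X(1)})$. From \cite{KT,BT} we take the strategy of finding elements of small order by random walks and then combining words by commutators, as in \cite{Ha}.

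Babai's conjecture predicts $\diam(G)\le(\log|G|)^{O(1)}$. It is known in bounded rank \cite{He,BGT,PS}. For classical groups of dimension $n$, the best previous bound valid over all fields is $q^{O(n\log^2n)}$ \cite{HMPQ}; see \cite{EMST} for a recent account. That bound is too large for our purpose.

The averaged covariance operator in Lemma \ref{proj} comes from Ozawa's proof of Gromov's theorem \cite{Oz}. Combining a finite-dimensional space with the commutator contraction from Jordan's theorem follows Kleiner \cite{Kl} and Shalom--Tao \cite{ST}. Lemma \ref{rank} is a short-word version of a result on fixed spaces \cite{GM}. Its proof is a supermodularity argument of Harder--Narasimhan type; compare \cite[Lemma 3.6]{VZ}, and see \cite{PR} on almost invariant subspaces. Lemma \ref{descent} uses dependent random choice, and the comparison of centralizers with conjugacy classes as in \cite{He}.

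\section{Proof of Theorem \ref{diam}}

\subsection{The General Bound}\label{general}

Let $G$ be a non-abelian finite simple group. We may assume that $d=\log|G|$ is large. Among the symmetric generating sets of size at most $3d$, choose $S$ with $\lambda=\lambda(S)$ \emph{minimal}. Let $v$ be a unit eigenvector for $\lambda$ in the real space $\ell^2(G)$, and put
\[ R=\lambda^{-1/2},\qquad b(g)=R(gv-v). \]
Then $b(gh)=b(g)+gb(h)$ and $\E_{s\in S}\|b(s)\|^2=2$. Hence $\|b(g)\|\le d|g|$.

Every generating set contains one of size at most $\log_2|G|$. So $\diam(G)\le CdR^2$ by (F2), and the minimality of $\lambda$ shows that
\begin{equation}\label{ext}
\text{every generating set of $G$ contains an element $g$ with }\|b(g)\|^2\ge2.
\end{equation}

In the next two lemmas we assume $\exp(d^{1/5})\le t\le R^{1/1000}$. Thus every fixed power of $d$ is $t^{o(1)}$. For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

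\begin{lem}\label{proj}
There is an orthogonal projection $P$ of rank $k\le\log|B_{t^{1000}}|/\log t$ such that, for all $s\in S$,
\[ \|sP-Ps\|\le t^{-10},\qquad \|(1-P)b(s)\|\le t^{-10}. \]
\end{lem}

\begin{proof}
Take an even integer $L\in[t^{70},t^{71}]$ and put $Z=L^5$. Define
\[ \Pi(Y)=\E_s\,sYs^{-1},\qquad K=\E_s\,b(s)\otimes b(s),\qquad A=\frac1L\sum_{i=0}^{L-1}\Pi^iK. \]
The operators $K$ and $A$ are positive semidefinite of trace $2$. We first show that
\begin{equation}\label{det}
\log\det(1+2LA)\le2\log|B_{L^{12}}|+4\le3d.
\end{equation}

Let $\xi$ be a standard Gaussian vector in $\ell^2(G)$. With probability at least $1/2$, all $g,h\in G$ satisfy
\[ |\ip{gv,\xi}|\le3\sqrt d,\qquad |\ip{gv-hv,\xi}|\le3\sqrt d\,\|gv-hv\|. \]
Fix such a $\xi$, and let $\Phi(g)=\|b(g)\|^2-2Z\ip{b(g),\xi}$. Then $\Phi\ge-9Z^2d$. Start at $1$, and multiply on the right by elements of $B_L$ for as long as this can lower $\Phi$ by at least $1$. We stop at some $g\in B_{L^{12}}$ with $\Phi(g)\le0$, so $\|b(g)\|\le6Z\sqrt d$. Put $w_g=g^{-1}(b(g)-Z\xi)$. For $y\in B_L$ we have
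\[ -1<\Phi(gy)-\Phi(g)=\|b(y)\|^2+2\ip{b(y),w_g}. \]

Let $X_i$ be the simple random walk on $G$, and let $Y_i=\ip{b(X_i),w_g}$ for $i\le L$. Then $Y_i\ge-d^2L^2$ and $|Y_i|\le9d^{3/2}LZ$. Since $\E\,b(X_i)=R((1-\lambda)^i-1)v$, we also have $|\E Y_i|\le9LZ\sqrt d/R\le1$. It follows that $\E|Y_i|\le3d^2L^2$, and so $\E Y_i^2\le27d^{7/2}L^3Z$. Therefore
\[ \ip{Aw_g,w_g}=\frac1L\sum_{i<L}\E(Y_{i+1}-Y_i)^2\le L^4Z=Z^2/L. \]

On the other hand, for each fixed $g$ the vector $w_g/Z$ is a translate of a standard Gaussian. Hence the mean of $\exp(-L\ip{Aw_g,w_g}/Z^2)$ is at most $\det(1+2LA)^{-1/2}$. Markov's inequality and a union bound give $1/2\le e|B_{L^{12}}|\det(1+2LA)^{-1/2}$. This proves \eqref{det}.

Put $\tau=L^{-1/3}$. By \eqref{det}, the number of eigenvalues of $A$ that are at least $\tau/2$ is at most $\log|B_{t^{1000}}|/\log t\le d$. So $[\tau/2,\tau]$ contains an open interval of length $\tau/(2d+2)$ free of eigenvalues. Let $P$ be the spectral projection for the eigenvalues above this interval. We have
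\[ \E_s\|sA-As\|_2^2=2\tr\big((A-\Pi A)A\big)=\frac2L\tr\big((K-\Pi^LK)A\big)\le\frac8L. \]
Comparing matrix entries in an eigenbasis of $A$ gives
\[ \|sP-Ps\|_2\le(2d+2)\tau^{-1}\|sA-As\|_2\le L^{-1/7}\le t^{-10}. \]

For the second estimate, let $A_0=\frac2L\sum_{i<L/2}\Pi^iK$. For $i<L/2$ we have $\Pi^iA_0\le2A$. Operator convexity of the inverse therefore gives $\Pi^i((1+LA_0)^{-1})\ge(1+2LA)^{-1}$. Since $\Pi$ is self-adjoint,
\[ \tr\big(K(1+2LA)^{-1}\big)\le\tr\big(A_0(1+LA_0)^{-1}\big)\le\frac1L\log\det(1+LA_0)\le\frac{3d}L. \]
Now $1-P\le(1+2L\tau)(1+2LA)^{-1}$. Hence $\E_s\|(1-P)b(s)\|^2=\tr(K(1-P))\le9d\tau$, which suffices.
\end{proof}

\begin{lem}\label{sep}
If $1\ne x\in B_t$, then $\|(x-1)P\|>1/5$.
\end{lem}

\begin{proof}
Write $\delta(g)=\|(g-1)P\|$. For $g\in B_{t^2}$, Lemma \ref{proj} gives $\|gP-Pg\|\le t^{-8}$ and $\|(1-P)b(g)\|\le t^{-5}$. Note that $gh-hg=(g-1)(h-1)-(h-1)(g-1)$. So for $g,h\in B_{t^2}$,
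\begin{gather*}
\delta(g^h)\le\delta(g)+2t^{-8},\qquad \delta([g,h])\le2\delta(g)\delta(h)+4t^{-8},\\
\|(g-1)b(h)\|\le d|h|\,\delta(g)+2t^{-5}.
\end{gather*}
The cocycle identity gives
\[ \|b([g,h])\|=\|(g-1)b(h)-(h-1)b(g)\|,\qquad \|b(g^h)\|=\|b(g)+(g-1)b(h)\|. \]

Suppose that $1\ne x_0\in B_t$ and $\delta(x_0)\le1/5$. By (F1) and simplicity, the $B_{2d}$-conjugates of any non-trivial element generate $G$. As $Z(G)=1$, we can define $x_{i+1}=[x_i,x_i^{y_i}]\ne1$ with $y_i\in B_{2d}$. For $i=O(\log\log t)$ these elements have length $t^{1+o(1)}$, and $\delta(x_{i+1})\le2\delta(x_i)^2+t^{-7}$. So $\delta(x_i)\le t^{-3}$ for some such $i$.

Then $z=x_{i+1}$ satisfies $\delta(z)\le3t^{-6}$ and $\|b(z)\|\le5d/t$. Hence $\|b(z^y)\|<1$ for all $y\in B_{2d}$. These conjugates generate $G$, contrary to \eqref{ext}.
\end{proof}

Let $\pi(g)=PgP$, viewed as an operator on the range of $P$.

\begin{prop}\label{growth}
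If $\exp(d^{1/4})\le u\le\min(R,e^d)$, then $\log|B_u|\ge c\log^2u$.
\end{prop}

\begin{proof}
By Lemma \ref{sep}, the operators $\pi(g)$ with $g\in B_{\sqrt t}$ are $1/6$-separated. They lie in the unit ball of a normed space of dimension $k^2$, so $|B_{\sqrt t}|\le13^{k^2}$. Put $\varphi(u)=\log|B_u|/\log^2u$ and take $t=u^{1/1000}$. The bound on $k$ gives an absolute constant $C_1\ge1$ with
\[ \varphi(u^{1/2000})\le C_1\varphi(u)^2\qquad\text{for }\exp(1000d^{1/5})\le u\le R. \]

Suppose that $C_1\varphi(u)\le1/2$ for some $u$ as in the statement. Let $i$ be least with $2^{2^i}\ge d^3$. Since $2000^i=(\log d)^{O(1)}$, we may iterate the inequality $i$ times. We obtain $\varphi(u^{2000^{-i}})\le d^{-3}$. But $\varphi\ge(\log2)/d^2$ throughout this range, a contradiction.
\end{proof}

If $R\ge\exp(d^{1/4})$, take $u=\min(R,e^d)$. Then $c\log^2u\le d$, so $R\le\exp(C\sqrt d)$. This proves Theorem \ref{diam}(i).

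\subsection{Two Lemmas on Short Words}

\begin{lem}\label{socle}
Let $Y\ne1$ be a finite group with trivial soluble radical and socle $E=T_1\times\dots\times T_m$. Put
\[ \Delta=e^{C\sqrt{m\log m}}(\log|Y|)^C\max_i\diam(T_i). \]
For any generating set of $Y$, all elements of $E$ have length at most $\Delta$. If the $T_i$ are isomorphic, then $\diam(Y)\le\Delta$.
\end{lem}

\begin{proof}
Let $K$ be the kernel of the action of $Y$ on the set of factors. A permutation group of degree $m$ has diameter at most $e^{C\sqrt{m\log m}}$ \cite{BS}. By Schreier's lemma, $K$ has generators of length at most $2\diam(Y/K)+1$. By (F6) we have $K'''=E$, so three applications of (F1) give generators of $E$. Dona \cite{Do} proved that $\diam(E)\le Cm^3\log|E|\max_i\diam(T_i)$, and the first claim follows. For the second, apply (F1) to the abelian layers of $K/E$, whose exponents divide $|\Out(T_1)|$.
\end{proof}

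\begin{lem}\label{rank}
Let a finite group $H$ act irreducibly on a space $U$ of dimension $u>1$. For any generating set, some element $w$ of length at most $Cu^2\log|H|$ satisfies $\rk(w-1)>u/4$.
\end{lem}

\begin{proof}
Choose $j\le Cu^2\log|H|$ with $|B_{j+2}|\le(1+1/(100u^2))|B_j|$. Suppose that $\rk(g-1)\le u/4$ for all $g\in B_j$. Let $\Gamma_g\le U\oplus U$ be the graph of $g$. For a subspace $\Lambda\le U\oplus U$, put
\[ F_\theta(\Lambda)=\E_{g\in B_j}\dim(\Lambda\cap\Gamma_g)-\theta\dim\Lambda. \]
This function is supermodular:
\[ F_\theta(\Lambda)+F_\theta(\Lambda')\le F_\theta(\Lambda+\Lambda')+F_\theta(\Lambda\cap\Lambda'). \]
By the choice of $j$, it changes by at most $1/(100u)$ when $\Lambda$ is moved by an element of $B_1\times B_1$.

The function $\theta\mapsto\max F_\theta$ is convex and has at most $2u+1$ linear pieces. So it is linear on some interval $[\theta-\eta,\theta+\eta]\subseteq[1/2,2/3]$ with $\eta=1/(30u)$. A maximizer $\Lambda$ of $F_\theta$ then also maximizes $F_{\theta\pm\eta}$. Hence every subspace $\Lambda''$ satisfies
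\[ F_\theta(\Lambda'')\le F_\theta(\Lambda)-\eta\,|\dim\Lambda''-\dim\Lambda|. \]
If an element of $B_1\times B_1$ moved $\Lambda$ to some $\Lambda'\ne\Lambda$, supermodularity would give $2\eta\le1/(100u)$, which is false.

So $\Lambda$ is invariant under $H\times H$, and is one of $0$, $U\oplus0$, $0\oplus U$, $U\oplus U$. In each case $F_\theta(\Lambda)\le0$. But $F_\theta(\Gamma_1)\ge3u/4-2u/3>0$.
\end{proof}

\subsection{Bounded Fields}

Since $\log|G|\le Cr^2\log q$, part (i) of Theorem \ref{diam} implies part (ii) when $q\to\infty$. It remains to treat classical groups over a fixed field. Replace $q$ by $q^2$ in the unitary case. Then $G$ is the quotient of a group $\tilde G\le GL_n(q)$ by its scalars, with $q$ fixed and $n\to\infty$. We must show that $\log R=o(n)$.

Suppose instead that $R\ge e^{\varepsilon n}$ along a sequence. In this subsection we pass freely to subsequences, and implied constants may depend on $q$ and $\varepsilon$. Apply \S\ref{general} with $t=e^{\varepsilon n/1000}$, so that $k=O(n)$. Word length and the action on $\ell^2(G)$ are pulled back to $\tilde G$.

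Call a set \emph{short} if its elements have length at most $\sqrt t\,e^{o(n)}$. Call it \emph{large} if it has at least $e^{\beta n^2}$ elements for some fixed $\beta>0$. By Proposition \ref{growth}, $\tilde G$ has a short large subset.

Put $\omega(g)=\|(g-1)P\|_2$. For short $g,h$ we have
\begin{equation}\label{omega}
\|\pi(g)-\pi(h)\|_2=\omega(g^{-1}h)+o(1),\qquad \omega(g^h)=\omega(g)+o(1).
\end{equation}
If $g$ is short and not scalar, then $1/5\le\omega(g)\le2\sqrt k$.

\begin{lem}\label{descent}
Fix $\gamma>0$. Let $H$ be generated by a short large set $\Sigma$. Let $U$ be a composition factor of the $H$-module $\overline\F_q^{\,n}$, of dimension $u\ge\gamma n$. Then there is a short large set $\Sigma'\subseteq H$ such that every composition factor of $\ip{\Sigma'}$ on $U$ has dimension at most $0.99u$.
\end{lem}

\begin{proof}
The Galois conjugates of $U$ are also composition factors. So $U$ is defined over a field $F$ with $|F|\le q^{1/\gamma}$. Let $N$ be the set of elements of $H$ having an eigenspace of dimension at least $0.99u$ on $U$. It is symmetric, is closed under conjugation, and contains the scalars in $H$. All ranks below are taken on $U$.

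We may assume $1\in\Sigma=\Sigma^{-1}$. Put $J=\lfloor n^{1/4}\rfloor$ and $K=2^J$. The product sets $A_j=\Sigma^{K^j}$ with $0\le j\le J$ are short. Let $\rho_j$ be the minimum of $\omega$ on $A_j\setminus N$, or $2\sqrt k$ if this set is empty. Both $n^{-2}\log|A_j|$ and $-\log\rho_j$ are non-decreasing in $j$, with total increase $O(\log n)$. So for some $j<J$, writing $A=A_j$ and $\rho=\rho_j$, we have
\begin{equation}\label{scale}
|A^K|\le|A|e^{o(n^2)},\qquad \omega\ge(1-o(1))\rho\ \text{ on }A^K\setminus N.
\end{equation}

\emph{Case 1: $|N\cap A^8|\ge|A|e^{-o(n^2)}$.} The large eigenspace of an element of $N$ is unique, so its eigenvalue lies in $F$. Take a most frequent eigenvalue, and divide the corresponding elements by one of them. This gives a set $N_1\subseteq A^{16}$ of size at least $|A|e^{-o(n^2)}$, with $\rk(h-1)\le u/50$ for all $h\in N_1$.

Choose $m=\lfloor\beta n\rfloor$ independent uniform vectors in $F^u$, where $\beta>0$ is small and fixed. Let $Y$ consist of the elements of $N_1$ that fix them all. Let $Y'$ consist of the $h\in A^K$ that fix them all and have $\rk(h-1)\ge u/25$. Then
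\[ \E|Y|\ge|N_1|\,|F|^{-mu/50},\qquad \E|Y'|\le|A^K|\,|F|^{-mu/25}=o(\E|Y|). \]
By considering $\E(|Y|-|Y'|)$, we find vectors for which $Y$ is large and $|Y|>|Y'|$.

Let $w$ be a word in $Y$ of length at most $K/16-1$. The set $wY$ lies in $A^K$ and fixes the vectors, but it is too big to lie in $Y'$. Hence $\rk(w-1)\le3u/50$. Since $K$ grows faster than any power of $n$, Lemma \ref{rank} shows that all composition factors of $\ip Y$ on $U$ have dimension at most $u/4$. Take $\Sigma'=Y$.

\emph{Case 2: $|N\cap A^8|\le|A|e^{-\beta n^2}$ for some fixed $\beta>0$.} Choose $x\in A\setminus N$ with $\omega(x)=\rho$, and put $\Sigma'=A^2\cap C_H(x)$. The group $C_H(x)$ preserves all the spaces $\ker(x-\mu)^i$. The successive quotients have dimension at most $\dim\ker(x-\mu)<0.99u$. So it suffices to show that $\Sigma'$ is large.

Suppose not. Since $|A|\le|x^A|\,|\Sigma'|$, we have $|x^A|\ge|A|e^{-o(n^2)}$. Fix a large integer $\nu$, and choose $y_1,\dots,y_\nu$ independently and uniformly in $A^4$. Put
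\[ D=\{g\in A: g^{-1}y_i\in x^A\text{ for all }i\}. \]
Then $\E|D|=|A|(|x^A|/|A^4|)^\nu\ge|A|e^{-o(n^2)}$. The probability that $y_i^{-1}y_j\in N$ for some $i\ne j$ is at most $\nu^2e^{-\beta n^2}$. So we can choose the $y_i$ with no such pair and with $|D|\ge|A|e^{-o(n^2)}$. Let $D'\subseteq D$ be maximal subject to $g^{-1}h\notin N$ for distinct $g,h\in D'$. Then
\[ |D'|\ge|D|/|N\cap A^2|\ge e^{\beta n^2-o(n^2)}. \]

Let $z$ be the mean of the $\pi(y_i)$. By \eqref{omega} and \eqref{scale}, every $g\in D'$ satisfies
\begin{align*}
\|\pi(g)-z\|_2^2&=\frac1\nu\sum_i\|\pi(g)-\pi(y_i)\|_2^2-\frac1{2\nu^2}\sum_{i,j}\|\pi(y_i)-\pi(y_j)\|_2^2\\
&\le\frac{\rho^2}2\Big(1+\frac1\nu+o(1)\Big).
\end{align*}
Moreover the points $\pi(g)$, $g\in D'$, are $(1-o(1))\rho$-separated.

Rankin's bound for spherical codes \cite{Ra}, applied after lifting a ball to a hemisphere, says that a ball of radius $\sqrt{(1+\eta)/2}$ in $\mathbb R^l$ contains at most $O_\eta(l^{C}(1+\eta)^{l/2})$ points at mutual distance at least $1$. With $l=k^2$ and $\eta=2/\nu$ we get $\log|D'|\le k^2/\nu+o(n^2)$. As $k=O(n)$, this is a contradiction for large $\nu$.
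\end{proof}

We now finish the proof. Fix $\gamma>0$ so small that, by part (i), non-abelian simple groups of order at most $q^{\gamma n^2}$ have diameter at most $t^{1/20}$. Each application of Lemma \ref{descent} lowers the sum of the squared dimensions of the composition factors by at least $0.01\gamma^2n^2$. So after boundedly many steps we have a short large set $\Sigma$ such that all composition factors of $H=\ip\Sigma$ on $\overline\F_q^{\,n}$ have dimension less than $\gamma n$. In particular $|H/O_p(H)|\le q^{\gamma n^2}$.

Let $M$ be the soluble radical of $H$, and let $E/M$ be the socle of $H/M$. By Lemma \ref{socle} and (F3), every element of $E/M$ has $\Sigma$-length at most $t^{1/10}$. By (F3) and (F6), $|H:E|=e^{O(n\log n)}$.

We claim that some soluble subgroup of $H$ contains a large set of elements of $\Sigma$-length at most $t^{1/10}$. If $|E/M|=e^{o(n^2)}$, then $M\cap\Sigma^{-1}\Sigma$ is large. Suppose instead that $E/M$ is large. Its factors outside $\Lie(p)$ contribute $e^{O(n\log^2n)}$ to its order, by (F3) and (F4). Each $T\in\Lie(p)$ has a Sylow $p$-subgroup of order at least $|T|^{1/3}$. So a Sylow $p$-subgroup of $E/M$ is large, and its preimage proves the claim.

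By (F5) and the pigeonhole principle, there is therefore a large $p$-subgroup $H_0$ generated by elements of $\Sigma$-length at most $2t^{1/10}$. It has derived length $O(\log n)$ and exponent at most $pn$. So $\diam(H_0)\le n^{O(\log n)}$ by (F1), and all of $H_0$ lies in $B_t$.

Average the conjugates of $P$ over $H_0$, and take the spectral projection for the eigenvalues above $1/2$. This gives an $H_0$-invariant projection $P'$ of rank $k$ with $\|P'-P\|\le2t^{-8}$. By Lemma \ref{sep}, the elements of $H_0$ act on its range by $1/6$-separated orthogonal operators. Complex representations of $p$-groups are monomial, so a subgroup of index at most $k!$ is unitarily diagonalizable. By separation, that subgroup has order at most $C^k$. Thus $|H_0|\le k!\,C^k=e^{O(n\log n)}$, although $H_0$ is large. This contradiction proves Theorem \ref{diam}.

\section{Proof of Theorem \ref{main}}

\subsection{The Lower Bound}

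Let $Q=Q(G)$ be the largest power of $p$ such that $PSL_2(Q)$ is a section of $G$. By \cite{BT}, $PSL_2(q^a)$ is a section of $G$ for every type in the table, so $Q\ge q^a\ge q^{r/2}$. Identities pass to sections. Hence \cite{Ha} gives
\[ \alpha(G)\ge(Q-1)/3\ge(q^a-1)/3. \]

\subsection{The Upper Bound}\label{upper}

We show that $\alpha(G)\le CQ$ and that $Q\le Cq^a$. All words lie in the free group on $x,y$. We begin with a weighted form of the commutator construction of \cite{Ha,KT}.

\begin{lem}\label{union}
Let $\sigma_1,\sigma_2$ be non-commuting words of length at most $l$, and let $w_1,\dots,w_m$ be non-trivial words. There is a non-trivial word $w$ with
\[ |w|\le2\Big(\sum_i\sqrt{|w_i|+2l}\Big)^2 \]
that lies in the normal closure of each $w_i$ in $\ip{\sigma_1,\sigma_2,w_1,\dots,w_m}$.
\end{lem}

\begin{proof}
In a free group, centralizers of non-trivial elements are cyclic and malnormal. So if $u,v\ne1$, then $[u,v^z]\ne1$ for some $z\in\{1,\sigma_1,\sigma_2\}$. The weight $W(u)=|u|+2l$ satisfies $W([u,v^z])\le2W(u)+2W(v)$.

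Let $\Omega=\sum_i\sqrt{W(w_i)}$ and $h_i=\lceil\log_2(\Omega/\sqrt{W(w_i)})\rceil$. By Kraft's inequality, there is a binary tree whose $i$th leaf has depth at most $h_i$. Combine the $w_i$ by such commutators along this tree. The result has weight at most $\sum_i2^{h_i}W(w_i)\le2\Omega^2$.
\end{proof}

We also \emph{compose} words. Given $v,w\ne1$, choose $z\in\{x,y\}$ such that $v$ and $v^z$ do not commute. Then $w(v,v^z)$ is non-trivial and has length at most $3|v||w|$. If $v(g,h)$ lies in a normal subgroup $N$ of $\ip{g,h}$, then the value of this word at $(g,h)$ is a value of $w$ on $N$. In particular, groups of derived length $j$ have a common identity of length at most $C^j$.

In $A_1(q)$, ${}^2B_2(q)$ and ${}^2G_2(q)$, every element order divides one of the integers among
\begin{equation}\label{orders}
2q,\qquad q\pm1,\qquad q\pm\sqrt{pq}+1.
\end{equation}
So Lemma \ref{union} gives these groups an identity of length $O(q)$, which proves the theorem for $A_1$ and ${}^2G_2$.

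From now on $a\ge2$. Only finitely many $G$ have $Q$ below a given bound, so we assume that $Q$ is large, and $o(1)$ refers to $Q\to\infty$. If $G$ is classical, let $\tilde G$ be the quasisimple group acting on the natural module, of dimension $n\le2a+4$. Otherwise let $\tilde G=G$, acting faithfully in characteristic $p$ and dimension $n\le248$. In both cases $n\le C\log Q$ and $\log|\tilde G|\le C\log^2Q$.

\subsubsection{Simple sections}

The \emph{index} of a prime $\ell\ne p$ is the order of $q$ modulo $\ell$. If $j\ge3$ and $p^j\ne64$, Zsigmondy's theorem gives a prime $\ell_j$ modulo which $p$ has order $j$. Its index is $e_j=j/\gcd(j,f)$, an integer multiple of $j/f$.

Suppose $G$ is classical. The eigenvalues of an element of $\tilde G$ are permuted, with multiplicities, by $\mu\mapsto\mu^q$, or by $\mu\mapsto\mu^{-q}$ in the unitary case. If $\ell$ is odd of index $e$, the orbit of a primitive $\ell$th root of unity has size $e$ in the first case. In the second it has size $2e$, $e/2$ or $e$, according as $e$ is odd, $2$ modulo $4$, or divisible by $4$. If $e_j\equiv2\pmod4$, then $e_{j/2}=e_j/2$. Therefore
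\begin{equation}\label{zs}
\text{for $\ell=\ell_j$ or $\ell=\ell_{j/2}$, these orbits have size at least $e_j\ge j/f$.}
\end{equation}
The second choice is needed only in the unitary case. We also note that $n\le2a+1$ unless $G$ is orthogonal. If $G$ is orthogonal, the order formulas show that the primes $\ell\ne p$ dividing $|G|$ have index at most $2a+2$.

\begin{lem}\label{fields}
Let $T\in\Lie(p)$ be a section of $G$, defined over $\F_{q'}$.
\begin{enumerate}
\item[(i)] If $T$ has type $A_2$, ${}^2A_2$ or $G_2$, then $q'\le CQ^{8/9}$.
\item[(ii)] If $T$ has type ${}^2B_2$ or ${}^2G_2$, then $q'\le CQ$. If moreover $G$ is classical, then $q'\le CQ^{8/9}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $q'=p^{f'}$. We may assume $q'>64$. Since $SL_3(q')\le G_2(q')$, we may ignore type $G_2$.

Suppose first that $G$ is classical. If $T=A_2(q')$, then \eqref{zs} with $j=3f'$ gives $3f'/f\le2a+1$, or $3f'/f\le2a+2$ in the orthogonal case. So $f'/f\le8a/9$, unless $G$ is orthogonal with $a=2$. In that case $n\le8$, and either $f'/f\le5/3$ or $q'=q^2$. If $q'=q^2$, then $T$ has an element whose order is divisible by primes of indices $3$ and $6$. In an orthogonal group the eigenvalues are closed under inversion, so a preimage has at least $12$ eigenvalues. This is impossible.

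If $T$ has type ${}^2A_2$ or ${}^2G_2$, then $\ell_{6f'}$ divides $|G|$. Hence $6f'/f\le4a+2\le5a$. If $T$ has type ${}^2B_2$, then $f'$ is odd, and $\ell_{4f'}$ and $\ell_{f'}$ divide $|G|$. When $e_{4f'}\equiv2\pmod4$ we have $e_{f'}=e_{4f'}/2$. So the argument for \eqref{zs} gives $4f'/f\le2a+2\le3a$.

Now suppose that $G$ is exceptional. Its $p'$-elements lie in maximal tori, so they have order $O(q^r)$, and order $O(q^2)$ for ${}^2F_4$. In (i), $T$ has a $p'$-element of order at least $q'^2/6$, and the table gives $q'\le CQ^{3/4}$. For $T={}^2G_2(q')$ we use $PSL_2(q')\le T$.

Finally let $T={}^2B_2(q')$. It has an element of order $q'-1$, which settles $G={}^2F_4(q)$. For the other exceptional groups, all indices are at most $4a$, except $18$ for ${}^2E_6$ and $30$ for $E_8$. So if $f'/f>a$, the prime $\ell_{4f'}$ forces $f'=9f/2$ or $f'=15f/2$ respectively. In the first case $\ell_{f'}$ has index $9$, and so does not divide $|{}^2E_6(q)|$. In the second case $q'-1$ has prime divisors of indices $15$ and $5$. The former puts our element in a torus of order $\Phi_{15}(q)$, and the latter does not divide this order.
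\end{proof}

\begin{lem}\label{small}
Let $T\in\Lie(p)$ be a section of $G$, not of type $A_1$, ${}^2B_2$ or ${}^2G_2$, with an element of order greater than $Q^{1/5}$. There are an integer $e\ge1$ and a number $\delta>0$, with $e\delta^{-2}\le CQ^{8/9}$, such that at least $\delta|T|$ non-identity elements of $T$ have order dividing $e$.
\end{lem}

\begin{proof}
Let $T$ have rank $r'$ over $\F_{q'}$. We use the following consequence of \cite[Theorem 1.3]{NP}. Suppose a maximal torus of the simply connected group corresponds to the twisted conjugacy class $\mathcal C$ of the Weyl group $W$. Then the proportion of elements whose semisimple part is conjugate into this torus is at least $|\mathcal C|/|W|$.

If $r'$ exceeds a large constant, then $T$ is classical. Choose a (signed) cycle type in which all cycles have length $\lfloor\sqrt{r'}\rfloor$, apart from one of length at most $2\sqrt{r'}$ whose sign meets any parity condition. Then $|\mathcal C|/|W|\ge\exp(-C\sqrt{r'}\log r')$, and the torus has exponent at most $q'^{C\sqrt{r'}}$. The exponent of a Sylow $p$-subgroup is at most $p(2r'+1)$. So we can take $e\delta^{-2}\le q'^{r'/4}\le Q(T)^{1/2}\le Q^{1/2}$.

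Otherwise $r'$ is bounded and $q'$ is large. Almost all elements are then regular semisimple, so any maximal torus gives $\delta\ge c$. There is one of exponent at most $q'+1$, except in types ${}^2D_l$ and ${}^3D_4$, where there is one of exponent at most $q'^2+q'+1$. The table gives $e\le CQ(T)^{2/3}\le CQ^{2/3}$, except in types $A_2$, ${}^2A_2$ and $G_2$. There Lemma \ref{fields}(i) applies.
\end{proof}

\subsubsection{Construction of the words}

Say that $H\le\tilde G$ has \emph{complexity at most $s$} if it has at most $s$ socle factors and its soluble radical has derived length at most $\sqrt s$. By (F3) and (F5), every subgroup has complexity at most $Cn$.

\begin{prop}\label{word}
Let $1\le s\le C\log Q$ and $Q'\ge Q^{0.95}$. There is a non-trivial word $w_{s,Q'}$ of length at most $\exp(Cs^{2/3})\,Q'$ that vanishes at every pair $(g,h)$ for which $H=\ip{g,h}\le\tilde G$ has the following properties:
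\begin{itemize}
\item $H$ has complexity at most $s$;
\item its socle factors in $\Lie(p)$ of types $A_1$, ${}^2B_2$ and ${}^2G_2$ have fields of size at most $Q'$.
\end{itemize}
\end{prop}

\begin{proof}
For such an $H$, let $M$ be the soluble radical and $E/M=T_1\times\dots\times T_m$ the socle of $H/M$. Elements of $S_s$ have order at most $\exp(Cs^{2/3})$, by Landau's theorem. So Lemma \ref{union} gives an identity of $S_s$ of length at most $\exp(Cs^{2/3})$. Compose it with an identity for derived length $3$. By (F6), we obtain a word $\sigma$ of length at most $\exp(Cs^{2/3})=Q^{o(1)}$ with $\sigma(g,h)\in E$ for all our pairs. Let $\sigma_1=\sigma$, and choose $\sigma_2\in\{\sigma^x,\sigma^y\}$ not commuting with $\sigma$.

We construct a list of non-trivial words with values in $E$, such that for every pair and every $i$, some word in the list has trivial $T_i$-component. It has three parts.

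(a) Take the words $\sigma^e$ with $1\le e\le Q^{1/5}$. These deal with all factors whose element orders are at most $Q^{1/5}$. By (F3), (F4) and Landau's theorem, this includes all factors outside $\Lie(p)$.

(b) For each power $q'\le Q'$ of $p$, take the words $\sigma^e$ with $e$ in the list \eqref{orders} for $q'$. These deal with types $A_1$, ${}^2B_2$ and ${}^2G_2$.

(c) There remain $Q^{o(1)}$ isomorphism types $T$, each with parameters $e,\delta$ from Lemma \ref{small}. Suppose $T_i\cong T$. Let $Y$ be the group induced by $H$ on the minimal normal subgroup of $H/M$ containing $T_i$. Theorem \ref{diam}(ii) gives $\diam(T)\le Q(T)^{o(1)}\le Q^{o(1)}$. So $\diam(Y)\le Q^{o(1)}$ by Lemma \ref{socle}.

Let $u$ be a lazy random word of a suitable length $Q^{o(1)}$. By (F2), with probability at least $\delta/(2m|\Out(T)|)\ge\delta Q^{-o(1)}$, the element $u(g,h)$ normalizes $T_i$ and induces on it a non-trivial inner automorphism of order dividing $e$. In that event $u\ne1$, and both words $[\sigma_j,u^e]$ have trivial $T_i$-component. At least one of these two words is non-trivial.

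There are at most $4n|\tilde G|^2$ triples $(g,h,i)$. By a union bound, some set of $\delta^{-1}Q^{o(1)}$ non-trivial words $u$ serves all the triples with $T_i\cong T$. For each such $u$, put a non-trivial $[\sigma_j,u^e]$ in the list.

The sums of the square roots of the lengths in (a), (b) and (c) are at most
\[ CQ^{3/10}|\sigma|^{1/2},\qquad C(Q'|\sigma|)^{1/2},\qquad Q^{4/9+o(1)}, \]
respectively; the sum in (b) is geometric. Apply Lemma \ref{union} with $\sigma_1,\sigma_2$. We get a non-trivial word of length at most $C|\sigma|Q'$. All the conjugating elements have values in $E$, so every component of its value is trivial. Thus its value lies in $M$. Compose it with an identity for derived length $\lfloor\sqrt s\rfloor$.
\end{proof}

\subsubsection{Groups of large rank}

Proposition \ref{word} is too expensive when $s$ is large and $Q'$ is close to $Q$. The next lemma shows that this combination is never needed.

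\begin{lem}\label{tight}
Let $G$ be classical with $n\ge n_0$, a large absolute constant. Suppose that $H\le\tilde G$ has a composition factor $T=PSL_2(q')$ with $q'=p^{f'}\ge Q^{0.95}$. Then $H$ has complexity at most $C(1+\log(Q/q'))$, and $q'\le q^a$.
\end{lem}

\begin{proof}
The group $H_1=H/O_p(H)$ acts faithfully on the direct sum $V$ of the composition factors of the natural module. Let $F$ be its Fitting subgroup, which is a $p'$-group, and let $E$ be the product of its components. Then $H_1/Z(F)$ embeds in $\Aut(F)\times\Aut(E)$.

The group $T$ has an element of order at least $e^{cn}$. So it is not a section of $S_{4n}$, nor, by (F4), of $GL_{2n}(\ell)$ for a prime $\ell\ne p$. Apply (F3) to the Frattini quotient of $F$ and to the number of components. We find that $T=L/Z(L)$ for some component $L$ of $H_1$.

Choose $\ell$ as in \eqref{zs} with $j=2f'$, and let $z\in L$ have order $\ell$. Every orbit of eigenvalues $\mu\ne1$ of $z$ has size at least $2f'/f>0.9n$. So there is exactly one such orbit, and its members have multiplicity one. By Clifford's theorem, $V$ is a semisimple $L$-module, and $z$ acts non-trivially on every non-trivial constituent. Hence $[V,L]$ is multiplicity-free over $\overline\F_q$. It follows that $D=C_{H_1}(L)$ acts on $[V,L]$ as an abelian group.

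A conjugate of $L$ other than $L$ would lie in $D$, and so would act trivially on $[V,L]$. This is impossible because $\dim[V,L]>0.9n$. So $L$ is normal. Write $V=[V,L]\oplus V_0$. Then $D'$ acts faithfully on $V_0$, and
\[ u:=\dim V_0\le n-2f'/f\le4+2\log_2(Q/q'). \]
The soluble radical of $H_1$ centralizes $L$, and so do the preimages of the other socle factors. By (F3) and (F5), there are at most $4u+1$ socle factors, and the radical of $H_1$ has derived length $O(\log(u+2))$.

The eigenvalues $\mu\ne1$ of $z$ form at most two Galois orbits over the field of the natural module. So $V$ has at most $u+2$ composition factors, and $O_p(H)$ also has derived length $O(\log(u+2))$. This proves the first claim.

Now suppose that $q'>q^a$. The orbit of eigenvalues then has size greater than $2a$. Its size is even, because $z$ is conjugate to $z^{-1}$ in $L$. Hence $G$ is orthogonal, $\ell$ has index $2a+2$, and $q'=q^{a+1}$. By the order formulas, $a+1$ is odd, and either $q$ is odd or $G={}^2D_{a+1}(q)$. The latter is impossible, since $\ell_{f'}$ has index $a+1$ and does not divide $|{}^2D_{a+1}(q)|$.

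So $q$ is odd. The module $[V,L]$ is irreducible for $L$ and has dimension at most $2a+4$. Since $a+1$ is odd, Steinberg's tensor product theorem shows that it is a twist of the natural module of $SL_2(q^{a+1})$, viewed over $\F_q$. All its invariant bilinear forms are therefore alternating. But a composition factor of an orthogonal module that has dimension greater than $n/2$ inherits a non-degenerate symmetric form. This is a contradiction.
\end{proof}

\subsubsection{Conclusion}

Suppose first that $G$ is exceptional or that $n<n_0$. Every subgroup of $\tilde G$ then has complexity at most an absolute constant $s$. By Lemma \ref{fields}(ii), the word $w_{s,CQ}$ is an identity of $\tilde G$, and its length is $O(Q)$.

To bound $Q$ in this case, write $Q=p^{f'}$. If $f'=1$, then $Q\le q^a$. Otherwise $2f'/f$ is the bounded integer $e_{2f'}$ divided by a positive integer, so it can take only finitely many values above $2a$. By \cite{BT} we have $(Q-1)/3\le\alpha(G)\le Cq^a(\log q)^C$, so $f'/f\le a+o(1)$. Hence $Q=q^a$ once $Q$ is large.

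Suppose finally that $G$ is classical with $n\ge n_0$. Lemma \ref{tight} gives $Q=q^a$. Consider the word $w_{Cn,\,Q^{0.95}}$, of length $Q^{0.95+o(1)}$, together with the words
\[ w_{C(1+i\log p),\ Q/p^i}\qquad(i\ge0,\ \ Q/p^i\ge Q^{0.95}). \]
Every pair in $\tilde G$ is killed by one of them. To see this, apply Lemmas \ref{fields}(ii) and \ref{tight}, using the largest socle factor of type $A_1$ in characteristic $p$ of the group generated by the pair. If there is no such factor over a field of size at least $Q^{0.95}$, the first word applies.

Lemma \ref{union}, with $\sigma_1=x$ and $\sigma_2=y$, now gives an identity of $\tilde G$, and hence of $G$, of length at most
\[ C\Big(Q^{0.48}+\sqrt Q\sum_{i\ge0}p^{-i/2}\exp\big(C(1+i\log p)^{2/3}\big)\Big)^2=O(Q). \]
Theorem \ref{main} follows. \qed

\end{document}
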